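\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Dual complexes in positive characteristic]{The dual complex of a klt
singularity in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\ep}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
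For a klt pair over an algebraically closed field of characteristic $p>0$, we
show that the dual complex of the fibre of a projective log resolution over any
point is contractible. There is no restriction on $p$ or on the dimension. In
characteristic zero this is a theorem of de Fernex, Koll\'ar and Xu, proved with
the minimal model program. We obtain the contraction instead by minimising a
convex functional on valuations, the convexity coming from Drinfeld's finite
dimensional models of arc spaces and the Frobenius morphism. As an application,
we prove that simple normal crossing degenerations of log Fano varieties in
characteristic $p$ have contractible dual complexes.
\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a normal variety over an algebraically closed field $k$, let $0\in Z$
be a closed point, and let $f:X\to Z$ be a resolution such that
$E=f^{-1}(0)_{\rm red}$ is a simple normal crossing (snc) divisor. The dual
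complex $\D(E)$ has a vertex for each component of $E$ and a cell for each
stratum, and its homotopy type does not depend on $f$ \cite{Th}. Over
$\mathbb C$, T.~de~Fernex, J.~Koll\'ar and C.~Xu proved that $\D(E)$ is
contractible if the singularity is klt (or dlt), and that the same holds for the
special fibre of an snc degeneration of rationally connected manifolds
\cite[Theorems 2 and 4]{dFKX}. Our aim is to prove the klt statement, and the
Fano case of the statement on degenerations, in characteristic $p$.

The proofs in \cite{dFKX} follow the dual complex through a run of the minimal
model program, so in characteristic $p$ this method is confined to low
dimensions; see Y.~Nakamura's theorem on log Fano threefolds for $p>5$
\cite{Na}. Methods based on the decomposition of the diagonal, such as those of
\cite{FR,Es} for degenerate fibres over finite fields, work in any dimension but
see only rational cohomology. This falls well short of contractibility: in
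characteristic zero every finite $\Q$-acyclic complex comes from a rational
singularity (see \cite[\S1]{dFKX}). We prove the following.

\begin{thm}\label{thm:main}
Let $(Z,\Delta)$ be a klt pair over an algebraically closed field of
characteristic $p>0$ and let $0\in Z$ be a closed point. Let $f:X\to Z$ be a
projective log resolution such that $E=f^{-1}(0)_{\rm red}$ is an snc divisor.
Then $\D(E)$ is contractible.
\end{thm}

The singularity need not be isolated, Cohen--Macaulay or $F$-pure. The existence
of $f$, which is needed to define $\D(E)$, is a hypothesis.

\smallskip
M.~Brown and T.~Foster \cite{BF} deduced from \cite{dFKX} that rationally
connected manifolds over $\mathbb C((t))$ have contractible Berkovich spaces, and
asked what happens over other non-archimedean fields. For dual complexes of Fano
degenerations in characteristic $p$ we obtain:

\begin{thm}\label{thm:fano}
Let $k$ be algebraically closed of characteristic $p>0$. Let $\phi:X\to T$ be a
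projective morphism from a smooth variety to a smooth curve with
$\phi_*\cO_X=\cO_T$, and let $0\in T$ be such that $E=\phi^{-1}(0)_{\rm red}$ is
an snc divisor. Suppose that over $T\setminus\{0\}$, $X$ is a log resolution of a
klt pair $(Z,\Delta)$, projective over $T\setminus\{0\}$, with $-(K_Z+\Delta)$
relatively ample. Then $\D(E)$ is contractible.
\end{thm}

In particular this applies whenever the generic fibre of $\phi$ is Fano. No
separable rational connectedness is assumed.

\bigskip
The idea of the proof is as follows. Say that a valuation $v$ is attached to a
valuation $\xi$ if there is a disc in the smooth locus with centre $\xi$ and
boundary $v$. Among the valuations attached to $\xi$ we minimise the log
discrepancy plus $\lambda$ times a convex penalty. By making two discs collide we
show that minimising sequences have a unique limit. This limit moves continuously
with $\xi$, it equals $\xi$ for $\lambda=\infty$, and it becomes independent of
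$\xi$ as $\xi$ approaches the singular point. The klt condition stops it from
falling into the singular point, so we get a contraction. Everything rests on one
inequality, Lemma \ref{lem:key}. We prove it by counting dimensions in Drinfeld's
model of the arc space \cite{Dr}. The count has an error term, which we remove
with Frobenius as in Mori's bend-and-break \cite{Mo}. The relation between arcs
and log discrepancies is due to Ein, Lazarsfeld and Musta\c t\u a \cite{ELM}, and
to Zhu \cite{Zhu} in characteristic $p$. Minimising over discs is modelled on
Poletsky's envelopes \cite{Po}, and deducing uniqueness of a valuation from
convexity of log discrepancies is in the spirit of Xu and Zhuang \cite{XZ}.

\bigskip
\emph{Notations and Conventions.} The field $k$ is algebraically closed of
characteristic $p>0$, and varieties are integral. In both theorems, ``log
resolution'' includes the condition that $X$ is smooth and that some snc divisor
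$E^+\subset X$ contains $E$, the exceptional locus and the strict transform of
$\Delta$. After blowing up strata of $E$, which subdivides $\D(E)$, we may and do
assume that $\D(E)$ is a simplicial complex. An \emph{arc} on $Y$ is a
$k$-morphism $\alpha:\Spec\Omega[[w]]\to Y$ with $\Omega$ a field; if it is
dominant, it \emph{induces} a valuation $\ord_\alpha$ of $k(Y)$. We write
$|g|_v=e^{-v(g)}$, and $A_X(v)$ for the log discrepancy of $v$ on a smooth variety
$X$.

\section{Lemmas}\label{sec:lemmas}

We work in a setting which covers both theorems. Let $Y$ be a normal affine
variety of dimension $d=n+1$, let $0\ne t\in\cO(Y)$, and put $Y^\circ=\{t\neq0\}$.
Let $U\subset Y^\circ$ be a smooth open set whose complement in $Y^\circ$ has
codimension at least two. Let $\omega$ be a rational section of $K_U^{\otimes r}$
with no zeros on $U$; poles are allowed. Let $\Val$ be the set of divisorial
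valuations $v=c\ord_{E_v}$ of $k(Y)$ with $v(t)=1$ and $v\geq0$ on $\cO(Y)$, and
put
\[
A(v)=c\,\bigl(1+\tfrac1r\ord_{E_v}\omega\bigr).
\]
We assume throughout that $A$ is bounded below on $\Val$.

Embed $Y$ in an affine space with coordinates $(x,y)$ so that
$x=(x_1,\dots,x_d):Y\to\A^d$ is generically \'etale. The function
$j=(dx_1\wedge\dots\wedge dx_d)^{\otimes r}/\omega$ is regular on $U$, hence on
$Y^\circ$, so $j=j_1/t^{M_0}$ with $j_1\in\cO(Y)$. Choose as many equations
vanishing on $Y$ as there are variables $y$, with Jacobian determinant in $y$ not
identically zero on $Y$. Add one more variable $y_0$ and an equation $h_0y_0=0$,
for a suitable polynomial $h_0$ divisible by $tj_1$. We obtain a system $F(x,y)=0$
whose Jacobian determinant $J=\det(\partial F/\partial y)$ is divisible by $tj_1$,
is nonzero on $Y$, and satisfies
\[
\{F=0,\ J\neq0\}=Y\setminus\{J=0\}\subset U .
\]

For $v\in\Val$ we choose a \emph{chart}: a smooth affine variety $Y_v$, birational
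over $Y$, with \'etale coordinates $\zeta_1,\dots,\zeta_d$ such that
$E_v=\{\zeta_1=0\}$. After shrinking, $\cO(Y_v)$ is generated over $\cO(Y)$ by
finitely many fractions $g_i/g_0$ with $g_i\in\cO(Y)$, where $g_0$ and $J$ are
units times positive powers of $\zeta_1$. For $a>0$ let $C_v(a)$ be the set of
arcs on $Y$ which lift to $Y_v$ with $\ord\zeta_1=a$. It is defined by the
conditions $\ord g_i\geq\ord g_0=a\ord_{E_v}g_0$, so membership depends only on a
finite jet. It contains every arc inducing $a\ord_{E_v}$. On $C_v(a)$ the Jacobian
of $x$ with respect to $\zeta$ has constant order
\begin{equation}\label{eq:jac}
e=\tfrac1r\bigl(\ord j+a\ord_{E_v}\omega\bigr).
\end{equation}

We shall use the following standard consequence of Hensel's lemma (cf.\
\cite[Lemma 3.4]{DL}).
\begin{itemize}
\item[(H)] Let $x:Y'\to\A^d$ be generically \'etale, with $Y'$ smooth, and let
$M>2e$. The jets of $Y'$ modulo $w^M$ along which the Jacobian has order $e$, and
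which have a given image in $\A^d$, form a set that is empty or of dimension $e$.
\end{itemize}
We say that an arc on $\A^d$ has \emph{codimension at most $c$} over a field if,
for all $M$, its coefficients modulo $w^M$ have transcendence degree at least
$dM-c$ over that field.

\begin{lem}\label{lem:codim}
Let $\alpha$ be an arc on $Y$ with $\nu=\ord_\alpha t>0$. If $x\circ\alpha$ has
codimension at most $c$ over $k$, then $\alpha$ induces $\nu v$ for some
$v\in\Val$, and $\nu A(v)+\frac1r\ord_\alpha j\leq c$.
\end{lem}

\begin{proof}
The closure of $x\circ\alpha$ in the arc space of $\A^d$ is an irreducible closed
cylinder. It does not dominate $\A^d$, since $\alpha$ is centred on $\{t=0\}$. By
\cite[Theorem A]{Zhu}, the generic arc of such a cylinder induces a divisorial
valuation. As $k(Y)$ is finite over $k(x)$, the arc $\alpha$ induces a divisorial
valuation $\nu v=a\ord_{E_v}$, and $\alpha\in C_v(a)$. By (H), for large $M$ the
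image under $x$ of the jets of $C_v(a)$ modulo $w^M$ has dimension $dM-a-e$. So
$c\geq a+e$, and we conclude by \eqref{eq:jac}.
\end{proof}

Let $v,\xi\in\Val$. We say that $v$ is \emph{attached} to $\xi$ if there is a
morphism $\Gamma:P\to Y$ from a smooth affine variety such that
\begin{itemize}
\item the set $\Gamma^{-1}(Y\setminus U)$ is a smooth irreducible divisor $H$, and
$\ord_H\circ\,\Gamma^*$ is a multiple of $v$;
\item there is a valuation ring $R$ dominating that of $\xi$ such that
$\Spec R\to Y$ lifts to $P$, with the closed point going to $H$.
\end{itemize}
Taking $P=Y_\xi$ shows that $\xi$ is attached to itself. Since $\Gamma^*t$
vanishes only on $H$, we have
\begin{equation}\label{eq:order}
v(g)\leq\xi(g)\qquad\text{for $v$ attached to $\xi$ and $g\in\cO(Y)$.}
\end{equation}
A \emph{good wedge} is a morphism $\Spec\Omega[[s,w]]\to Y$ for which the inverse
image of $Y\setminus U$ is the set $\{w=0\}$. It has a special arc, given by
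$s=0$, and a generic arc, defined over $\Omega((s))$.

\begin{lem}\label{lem:wedge}
Let $v,\xi\in\Val$.
\begin{enumerate}
\item If the special and generic arcs of a good wedge induce multiples of $\xi$
and $v$ respectively, then $v$ is attached to $\xi$.
\item Suppose that $v$ is attached to $\xi$ by means of $P$, and let $L$ be a
valued extension of $(k(Y),\xi)$. There is a finite normal extension $L'/L$ such
that, for each valuation ring $R$ of $L'$ over that of $L$, the map $\Spec R\to Y$
lifts to $P$ with the closed point going to $H$.
\item With $P$ as in (2), a dominant arc on $Y$ which lifts to $P$ with centre on
$H$ is, after extending its coefficient field, the special arc of a good wedge
whose generic arc induces a multiple of $v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Popescu's theorem \cite[Tag 07GC]{St}, $\Omega[[s,w]]$ is a filtered
colimit of smooth $k[w]$-algebras. So the wedge factors through a smooth
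$k[w]$-scheme $P$, on which we may impose finitely many relations that hold in
$\Omega[[s,w]]$. Let $i$ be the order of $g_0$ along the generic arc. We require
that $t$ is a unit times a power of $w$, that a power of $w$ lies in the ideal of
$Y\setminus U$, and that $g_0,g_1,\dots$ are divisible by $w^i$. Shrink $P$ around
the image of the closed point so that $H=\{w=0\}$ is irreducible. Near the centre
of the generic arc, $\Gamma$ lifts to $Y_v$ and $g_0$ is a unit times $w^i$. This
centre maps to the generic point of $E_v$, hence so does the generic point of $H$.
Thus $\ord_H\circ\,\Gamma^*$ is a multiple of $v$. The special arc gives the
required lift of $\xi$.

(2) Valued fields can be amalgamated, so a lift exists over some valued extension
of $\bar L$. The existence of a lift is an existential condition. By the model
completeness of algebraically closed nontrivially valued fields \cite{Ro}, a lift
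exists over $\bar L$, hence over a finite normal extension. All extensions of the
valuation to this field are conjugate.

(3) Take \'etale coordinates $p_1,p_2,\dots$ on $P$ with $H=\{p_1=0\}$, and
indeterminates $u_i$. Deform the lifted arc by $p_1\mapsto p_1(1+su_1)$ and
$p_i\mapsto p_i+su_i$ for $i>1$. The inverse image of $H$ is $\{w=0\}$, and the
generic arc is centred at the generic point of $H$.
\end{proof}

We now come to the main inequality. Let $\Omega\supset k$ be algebraically closed,
let $S$ be a normal surface over $\Omega$ with a closed point $o$, and let
$\gamma:S\to Y$ be a $k$-morphism with $\gamma^{-1}(Y\setminus U)=\{t=0\}\ni o$.
Let $\ep$ be a function vanishing at $o$ whose divisor has no component in
$\{t=0\}$. Let $B$ run over the components of $\{t=0\}$ through $o$, and $c$ over
the formal branches of $\{\ep=0\}$ at $o$. Assume that
\[
\ord_B\circ\,\gamma^*=\ord_B(t)\,\xi_B,\qquad
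\ord_c\circ\,\gamma^*=\ord_c(t)\,\xi_c,\qquad \xi_B,\xi_c\in\Val,
\]
where $\ord_c$ is the order at $o$ on the normalisation of $c$. Using Mumford's
local intersection numbers at $o$ \cite{Mu}, put
\begin{gather*}
\mu_c(B)=\frac{\ord_B(t)\,(B\cdot c)}{\ord_c(t)},\qquad
n_c=\operatorname{mult}_c(\dv\ep)\ord_c(t),\\
n_B=\sum_cn_c\,\mu_c(B)=\ord_B(t)\,(B\cdot\dv\ep).
\end{gather*}
Then $\mu_c(B)\geq0$ and $\sum_B\mu_c(B)=1$. For $\theta\in\cO_{S,o}$ we have
\begin{equation}\label{eq:mum}
\ord_c\theta\geq\sum_B(B\cdot c)\ord_B\theta ,
\end{equation}
and in particular $\xi_c(g)\geq\sum_B\mu_c(B)\xi_B(g)$ for $g\in\cO(Y)$.

\begin{lem}\label{lem:key}
Suppose that $v_B$ is attached to $\xi_B$ for each $B$. Let $G$ be a finite set of
nonzero elements of $\cO(Y)$ and let $\eta>0$. Then there are valuations $v_c$
attached to $\xi_c$ such that
\begin{align}
v_c(g)&\geq\sum_B\mu_c(B)\,v_B(g)\quad\text{for all $c$ and all $g\in G$},
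\label{eq:k1}\\
\sum_cn_cA(v_c)&\leq\sum_Bn_BA(v_B)+\eta .\label{eq:k2}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1: Reductions.} Let $S'\to S$ be finite and surjective with $S'$
normal. If $c'$ lies over $c$, then $\xi_{c'}=\xi_c$, and the projection formula
gives $\sum_{B'|B}\mu_{c'}(B')=\mu_c(B)$. Moreover
$\sum_{c'|c}n_{c'}=\deg(S'/S)\,n_c$. So the lemma for all points of $S'$ over $o$
implies the lemma for $o$: take for $v_c$ the $v_{c'}$ with the least value of
$A$. We may also pass to an \'etale neighbourhood of $o$, and replace $\ep$ by a
function with proportional divisor. We may therefore assume the following.
\begin{enumerate}
\item[(i)] Each $\Spec\cO_{S,B}\to Y$ lifts to a variety $P$ attaching $v_B$ to
$\xi_B$, with the closed point going to $H$.
\item[(ii)] $S$ is flat over a smooth curve $T$, and $\ep$ is a uniformiser at a
point $0\in T$. The generic fibre is smooth, the fibre $S_0$ is reduced, and the
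curves $B$ are sections. Thus $n_c=\ord_ct$ and $n_B=\ord_Bt$.
\item[(iii)] There is a finite flat $T$-morphism $\pi:S\to\Sigma$, of degree $N$
say, with $\Sigma$ affine and \'etale over $T\times\A^1_w$. The point $o$ is the
only one over $o'=\pi(o)$, we have $w(o')=0$, and $\pi$ is \'etale over
$\Sigma_0\setminus\{o'\}$.
\end{enumerate}
Here (i) comes from Lemma \ref{lem:wedge}(2) and persists under further covers,
and (ii) comes from a finite base change, normalisation and the reduced fibre
theorem \cite{BLR}. For (iii), choose $w$ with $dw\neq0$ on each component of
$S_0$ and localise in the \'etale topology. Localising further, we assume that
$\pi_*\cO_S$ is free, that $\{t=0\}=\bigcup B$, and that the divisor
$\dv\Nm_\pi(J\circ\gamma)$ is finite over $T$ and meets $\Sigma_0$ only at $o'$.

Let $\delta$ be the colength of $\cO_{S_0,o}$ in its normalisation. We will prove
the lemma with $\eta=d\delta$. This is enough. Indeed, compose $\gamma$ with the
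$i$-th power of the absolute Frobenius of $S$, twisting the $\Omega$-structure of
the source so that this is an $\Omega$-morphism. The new surface is a conjugate of
$S$, so it satisfies (i)--(iii) with the same $\delta$ and the same $\mu_c(B)$,
while $n_c$ and $n_B$ are multiplied by $p^i$. Hence the error becomes
$d\delta/p^i$.

\smallskip
\emph{Step 2: A finite dimensional model.} We follow Drinfeld \cite{Dr}. View $x$
and $y$ as tuples of sections of $\pi_*\cO_S$. In a basis, $F=0$ becomes a system
$\mathbf F=0$ over $\cO_\Sigma$, whose Jacobian matrix $\mathbf J$ in the
components of $y$ is square with determinant $\Nm J$. Fix a large integer
$m\geq2$. Let $\M_\ell$ be the $T$-scheme of finite type parametrising triples
$(D,\bar x,\bar y)$, where $D$ is an effective divisor of degree $\ell$ on a fibre
of $\Sigma/T$, $\bar x$ is given modulo $(m+1)D$, $\bar y$ is given modulo $mD$,
the function $\det\mathbf J$ generates $\cO(-D)$ modulo $2D$, and
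\[
\mathbf F\equiv0\bmod mD,\qquad \adj(\mathbf J)\,\mathbf F\equiv0\bmod(m+1)D .
\]
Given the other conditions, the last one does not depend on a lift of $\bar y$.

Let $x,y_1$ lift $\bar x,\bar y$ to the completion along $D$, and let $q$ be a
local equation of $D$. Substitute $y=y_1+q^my'$ in $\mathbf F$, multiply by
$\adj\mathbf J(x,y_1)$ and divide by $q^{m+1}$. The result has the form
\[
(\text{unit})\cdot y'=(\text{constant})+q^{m-1}\cdot(\text{polynomial in }y'),
\]
and has a unique solution. So, over any noetherian base, a point of $\M_\ell$
together with a lift $x$ of $\bar x$ is the same as a divisor $D$ together with a
morphism $\gamma'$ from the completion of $S$ along $\pi^{-1}(D)$ to $Y$ such that
$\dv\Nm(J\circ\gamma')=D$. (It lands in $Y$ because $J\circ\gamma'$ is not a zero
divisor.)

The degrees along $D$ of $\Nm t$, $\Nm j_1$ and $\Nm(J/tj_1)$ are upper
semicontinuous on $\M_\ell$ and add up to $\ell$, so they are locally constant.
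Hence so is
\[
\kappa=\tfrac1r\deg_D\Nm(j\circ\gamma').
\]
Write $n_Bv_B=a_B\ord_{E_{v_B}}$; the number $a_B$ is an integer, by (i) and Lemma
\ref{lem:wedge}(3). Let $\G_\ell$ be the subset of the generic fibre of
$\M_\ell\to T$ where $D$ contains every $\pi(B)$, the arc of $\gamma'$ at each $B$
lies in $C_{v_B}(a_B)$, and $\gamma'$ maps all other points of $\pi^{-1}(D)$ to
$U$. For large $m$, chosen independently of $\ell$, this is a well defined
constructible set.

\smallskip
\emph{Step 3: Every irreducible component of $\G_\ell$ has dimension at least}
\begin{equation}\label{eq:dim}
(m+1)dN\ell-\kappa-\sum_Bn_BA(v_B).
\end{equation}
We work on the geometric generic fibre of $S$, which is a smooth curve, and take a
general closed point of the component. At each point $s$ of $\pi^{-1}(D)$ the map
$\gamma'$ factors through a smooth variety with \'etale coordinates $\zeta$,
namely $Y_{v_B}$ if $s=B$ and an open subset of $U$ otherwise. Truncating at high
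order, we may assume that $\zeta\circ\gamma'$ is polynomial in a local parameter
$w_s$. Let $\Pi$ be the vector space of all such collections of polynomials, of
degree less than a large bound, in which $\zeta_1$ is divisible by $w_B^{a_B}$ at
each $B$. An \'etale neighbourhood $\Pi'$ of our point in $\Pi$ parametrises
deformations of $\gamma'$. By Weierstrass preparation for $\Nm J$ we get a
morphism $\Pi'\to\M_\ell$, which lands in $\G_\ell$ after shrinking $\Pi'$.

On a fibre of this morphism the divisor $D'$ is fixed. At each point $s'$ of
$\pi^{-1}(D')$, the map $x\circ\gamma'$ is fixed modulo the power
$M_{s'}=(m+1)\ord_{s'}\pi^*D'$ of a local parameter, and $\sum
M_{s'}=(m+1)N\ell$. Let $e_{s'}$ be the order at $s'$ of the Jacobian of $x$ with
respect to $\zeta$. For $s'=B$ it is given by \eqref{eq:jac}. At the other points
$e_{s'}\leq\frac1r\ord_{s'}j\leq\ord_{s'}\pi^*D'$, because $\omega$ has no zeros
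on $U$ and $j_1$ divides $J$. In all cases $M_{s'}>2e_{s'}$. By (H), the jets of
$\zeta\circ\gamma'$ of order $M_{s'}$ at the points $s'$ range over a set of
dimension at most
\[
\sum e_{s'}\leq\kappa+\tfrac1r\sum_Ba_B\ord_{E_{v_B}}\omega .
\]
By interpolation, $\Pi$ maps linearly onto a subspace of codimension $\sum a_B$ in
the $(m+1)dN\ell$-dimensional space of all such jets. So the codimension of the
fibre in $\Pi'$ is at least \eqref{eq:dim}, and the claim follows.

\smallskip
\emph{Step 4: Passage to the special fibre.} The morphism $\gamma$ gives a section
$\sigma$ of $\M_\ell\to T$ for some $\ell$. Over the generic point of $T$, deform
$\gamma$ at each $B$ by a good wedge from Lemma \ref{lem:wedge}(3), and leave it
unchanged at the other points of $\pi^{-1}(D)$. This shows that $\sigma$ lies in
the closure $\C$ of an irreducible component of $\G_\ell$. Let $\C_1$ be an
irreducible component of the fibre $\C_0$ containing $\sigma(0)$. At its generic
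point write $D=\ell'o'+D''$ with $o'\notin D''$. We claim that, at this point,
\begin{enumerate}
\item[(a)] $\gamma'$ maps $\pi^{-1}(D'')$ to $U$;
\item[(b)] the point of $\M_{\ell'}$ obtained by restricting to $\ell'o'$ has
transcendence degree over $\Omega$ at least \eqref{eq:dim}, with $\ell,\kappa$
replaced by the corresponding numbers $\ell',\kappa'$.
\end{enumerate}
Near a general closed point of $\C_1$ the divisor splits into two disjoint parts.
So $\M_\ell$ is \'etale locally a product $\M_{\ell'}\times_T\M''$, and $\G_\ell$
is the product of $\G_{\ell'}$ with the open subset of $\M''$ where $\gamma'$
lands in $U$. Near $D''$ both $S$ and $\Sigma$ are \'etale over $T\times\A^1$, by
(iii). Therefore $\M''$, with this open subset, is \'etale locally a constant
family $T\times\M''_0$. It follows that each local component of $\C$ is a product
$\C'\times\C''$, where $\C'$ is a local component of the closure of $\G_{\ell'}$
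and $\C''$ is an irreducible component of $\M''_0$ meeting the open subset. Thus
$\C_1$ is locally the product of $\C''$ with a component of $\C'_0$. This gives
(a). It also gives (b), by Step 3, since every component of $\C'_0$ has the
dimension of the generic fibre of $\C'$.

\smallskip
\emph{Step 5: The valuations $v_c$.} Choose a morphism
$\Spec\Omega_0[[s]]\to\C_1$ taking the closed point to $\sigma(0)$ and the generic
point to the generic point. Then $D$ is defined by a Weierstrass polynomial
$q\in\Omega_0[[s]][w]$. Lift $\bar x$ to a tuple $x^\flat$ over $\Omega_0[[s,w]]$
which reduces to $x\circ\gamma$ modulo $s$. Put $x=x^\flat+sq^{m+1}u$, where the
components of $u$ are power series in $w$ whose coefficients are independent
indeterminates over $\Omega_0$. Solve for $y$ as in Step 2, and restrict to the
normalisation of a branch $c$, with parameter $w_c$. We get a morphism
$\Spec\Omega_1[[s,w_c]]\to Y$ with special arc $\gamma|_c$. The inverse image of
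$Y\setminus U$ lies in $\{q=0\}$, so by (a) it lies in $\{w_c=0\}$. Since $t$ is
not a unit, this is a good wedge, and its generic arc $\alpha_c$ has
$\ord_{\alpha_c}t=n_c$.

For given $x$ there are only finitely many solutions $y$ with $J\neq0$ on each
branch. So by (b), the tuple $\bar x$ modulo $w^{(m+1)\ell'}$ has codimension at
most $\kappa'+\sum n_BA(v_B)$ in the space of all such tuples, and $x$ is a
generic lift of it. Passing from $S_0$ to its normalisation increases the
codimension by $d\delta$. Hence the codimensions of the arcs $x\circ\alpha_c$ over
$\Omega$, and a fortiori over $k$, add up to at most
$\kappa'+\sum n_BA(v_B)+d\delta$. Also $\kappa'=\frac1r\sum_c\ord_{\alpha_c}j$. By
Lemma \ref{lem:codim}, $\alpha_c$ induces $n_cv_c$ with $v_c\in\Val$, and
\eqref{eq:k2} holds with $\eta=d\delta$. By Lemma \ref{lem:wedge}(1), $v_c$ is
attached to $\xi_c$.

Finally let $g\in G$, and let $I\subset\cO_S$ be the ideal of functions of order
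at least $n_Bv_B(g)$ along each $B$. The quotient $\cO_S/I$ is finite and flat
over $T$. On $\G_\ell$, and so on $\C$, we have $D\geq\sum n_B\pi(B)$. Therefore
$I\supset\cO_S(-m\pi^*D)$ once $m\geq\max v_B(g)$, and $g\circ\gamma'$ modulo $I$
is a section of a vector bundle on $\C$. It vanishes on $\G_\ell\cap\C$, hence on
$\C$. So $\ord_{\alpha_c}g\geq\min_{\theta\in I}\ord_c\theta$, and \eqref{eq:k1}
follows from \eqref{eq:mum}.
\end{proof}

For the rest of this section fix a finite set $G$ of nonzero elements of $\cO(Y)$.
For $v,\xi\in\Val$ and $\lambda\geq1$ put
\begin{gather*}
\Phi_\lambda(v)=A(v)+\lambda\sum_{g\in G}|g|_v,\qquad
\beta(v)=\bigl(|g|_v^{1/2}\bigr)_{g\in G}\in[0,1]^G,\\
V(\xi,\lambda)=\inf\{\Phi_\lambda(v): v\text{ attached to }\xi\}.
\end{gather*}
The number $V(\xi,\lambda)$ lies between $\inf A$ and $\Phi_\lambda(\xi)$.

Consider a smooth variety birational to $Y$, with an snc divisor whose complement
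is an open subset of $U$ on which $\omega$ is regular. The monomial valuations at
the generic point of a stratum form a cone, with coordinates the weights $\xi_i$
of the components through the stratum. A \emph{cell} is a closed rational
polyhedron in such a cone whose rational points lie in $\Val$. The function $A$ is
linear on a cell. Every single element of $\Val$ is a cell.

\begin{lem}\label{lem:convex}
Let $\xi,\xi'$ be rational points of a cell, let $v,v'$ be attached to $\xi,\xi'$,
and let $\theta\in(0,1)\cap\Q$ and $\eta>0$. Then there is a valuation $v''$
attached to $\theta\xi+(1-\theta)\xi'$ such that
\[
A(v'')\leq\theta A(v)+(1-\theta)A(v')+\eta,\qquad
v''(g)\geq\theta v(g)+(1-\theta)v'(g)\quad(g\in G).
\]
\end{lem}

\begin{proof}
Passing to a face, we may assume $\xi_i+\xi_i'>0$ for all $i$. Choose sufficiently
divisible positive integers $a,a'$ with $a/(a+a')=\theta$. Take \'etale
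coordinates $\zeta_i$ near the generic point of the stratum which include
equations of the components through it. Let $\Omega$ be an algebraically closed
field containing the function field of the stratum and indeterminates $u_i$. For
the equations of the components put
\[
\zeta_i=u_i\,w^{a\xi_i}(w-\ep)^{a'\xi'_i},
\]
and give the other coordinates their values at the generic point of the stratum.
This defines a map on an \'etale neighbourhood $S$ of the origin in $\A^2_\Omega$.
The function $t$ is a unit times $w^a(w-\ep)^{a'}$, and $\{t\neq0\}$ maps to $U$.
As the $u_i$ are indeterminates, the curves $w=0$ and $w=\ep$ and the branch
$\ep=0$ induce $a\xi$, $a'\xi'$ and $a\xi+a'\xi'$. In particular functions on $Y$
have no poles on $S$, so we have a morphism $S\to Y$. Now apply Lemma
\ref{lem:key}.
\end{proof}

Thus $V(\cdot,\lambda)$ is convex on the rational points of a cell. Taking
$\theta=1/2$ and using $2\sqrt{ab}=a+b-(\sqrt a-\sqrt b)^2$, we get, for the
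Euclidean norm,
\[
\|\beta(v)-\beta(v')\|^2\leq
\Phi_\lambda(v)+\Phi_\lambda(v')-2V\bigl(\tfrac{\xi+\xi'}2,\lambda\bigr).
\]
The case $\xi=\xi'$ shows that $\beta$ has the same limit along all minimising
sequences for $V(\xi,\lambda)$. We denote this limit by
$b(\xi,\lambda)\in[0,1]^G$. For $v$ attached to $\xi$, and $\xi,\xi'$ in one cell,
we then have
\begin{align}
\|\beta(v)-b(\xi,\lambda)\|^2&\leq\Phi_\lambda(v)-V(\xi,\lambda),\label{eq:b1}\\
\|b(\xi,\lambda)-b(\xi',\lambda)\|^2&\leq
V(\xi,\lambda)+V(\xi',\lambda)-2V\bigl(\tfrac{\xi+\xi'}2,\lambda\bigr),
\label{eq:b2}\\
\|b(\xi,\lambda)-b(\xi,\lambda')\|^2&\leq|G|\,|\lambda-\lambda'|,\label{eq:b3}\\
\|b(\xi,\lambda)-\beta(\xi)\|^2&\leq(A(\xi)-\inf A)/\lambda.\label{eq:b4}
\end{align}
Here \eqref{eq:b3} follows from \eqref{eq:b1}, and \eqref{eq:b4} follows from
$V(\xi,\lambda)\leq\Phi_\lambda(\xi)$ and \eqref{eq:order}. The last two facts
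also show that $\limsup A(v)\leq A(\xi)$ along a minimising sequence.

Convexity on a cell does not exclude a jump of $b$ at the boundary, and it says
nothing about the behaviour at infinity. We deal with both by projecting to affine
space. A \emph{projection} is a tuple $z=(z_1,\dots,z_n)$ in $\cO(Y^\circ)$,
together with a number $R_0\geq0$, such that
\begin{itemize}
\item $(t,z)$ is a finite morphism from $Y^\circ$ onto $T^\circ\times\A^n$, for
some open $T^\circ\subset\A^1$;
\item every divisorial valuation with $v(t)=1$ and $v(z_i)>R_0$ for all $i$ lies
in $\Val$.
\end{itemize}
Let $\tau\in\Q^n$ with all $\tau_i>R_0$. Extend the monomial valuation of $k(t,z)$
with weights $(1,\tau)$ to an algebraic closure. The $[k(Y):k(t,z)]$ embeddings of
$k(Y)$ in this closure, counted with their inseparable multiplicity, give a list
of elements of $\Val$. The list does not depend on the extension, and we call its
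members the \emph{sheets} over $\tau$.

\begin{lem}\label{lem:sheets}
Fix a projection and a number $\lambda\geq1$.
\begin{enumerate}
\item For each finite set $G'\subset\cO(Y)$, the sum over the sheets $\xi$ over
$\tau$ of the Dirac masses at $\bigl((|h|_\xi)_{h\in G'},\,b(\xi,\lambda)\bigr)$
is a weakly continuous function of the rational point $\tau$.
\item There is a finite subset of $[0,1]^G$ whose distance from $b(\xi,\lambda)$
tends to $0$ as $\min_i\tau_i\to\infty$, for all sheets $\xi$ over $\tau$.
\item For $R_1>R_0$, $V(\xi,\lambda)$ is bounded on the sheets over the points
$\tau$ with $\min_i\tau_i\geq R_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $h\in\cO(Y)$ and integers $k_g\geq0$, and put
$\Psi(\xi,\beta)=|h|_\xi\prod_g\beta_g^{2k_g}$. For $0\leq\eta\leq1$ let
$V_\eta(\xi)$ be the infimum of $\Phi_\lambda(v)+\eta\Psi(\xi,\beta(v))$ over the
$v$ attached to $\xi$, and let $\Theta_\eta(\tau)$ be the sum of $V_\eta$ over the
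sheets over $\tau$. In the situation of Lemma \ref{lem:key}, the inequalities
\eqref{eq:mum}, \eqref{eq:k1}, \eqref{eq:k2} and the convexity of the exponential
give
\begin{equation}\label{eq:sub}
\sum_cn_cV_\eta(\xi_c)\leq\sum_Bn_BV_\eta(\xi_B).
\end{equation}

We claim that $\Theta_\eta$ is convex and is nonincreasing in each coordinate. Let
$\Omega$ be the algebraic closure of $k(u_1,\dots,u_n)$ and consider the map on
$\A^2_\Omega$ given by
\[
t=w^a(w-\ep)^{a'},\qquad z_i=u_i\,w^{l_i}(w-\ep)^{l'_i}.
\]
Here $a>0$ and $l=a\tau$. Either $a'>0$ and $l'=a'\tau'$, or $a'=0$ and $l'$ is a
positive multiple of a coordinate vector. Let $S$ be the normalisation of a
neighbourhood of the origin in a finite normal extension of $\Omega(\ep,w)$
containing all the embeddings of $k(Y)$ over $k(t,z)$. Each embedding gives a
morphism $\gamma:S\setminus\{t=0\}\to Y^\circ$. As the embedding varies, a curve
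of $S$ over $w=0$ induces the sheets over $\tau$. In the first case, a curve over
$w=\ep$ induces those over $\tau'$. A branch over $\ep=0$ induces those over
$(l+l')/(a+a')$. The multiplicities are correct because the characteristic
polynomial over $k(t,z)$ of an element of $\cO(Y^\circ)$ factors on
$S\setminus\{t=0\}$ into the linear terms given by the embeddings. Since the
sheets lie in $\Val$, each $\gamma$ extends to $S$.

We check that $\gamma^{-1}(Y\setminus U)=\{t=0\}$ after shrinking. Let $C$ be a
curve in $\A^2_\Omega$ not contained in $\{t=0\}$. If $C$ is not $\{w=\ep\}$, then
on $C$ the field $k(u,w,\ep)$ has transcendence degree at least $n+1$ and is
algebraic over $k(t,z,\ep)$. If $C=\{w=\ep\}$, then $a'=0$, and $t$ and $n-1$ of
the $z_i$ are algebraically independent on $C$. In both cases $k(t,z)$ has
transcendence degree at least $n$ on $C$. As $\dim(Y^\circ\setminus U)\leq n-1$,
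only finitely many points of $S\setminus\{t=0\}$ map outside $U$.

Sum \eqref{eq:sub} over all embeddings and all points of $S$ over the origin. This
gives
\[
(a+a')\,\Theta_\eta\Bigl(\frac{l+l'}{a+a'}\Bigr)\leq
a\,\Theta_\eta(\tau)+a'\,\Theta_\eta(\tau'),
\]
with the last term omitted if $a'=0$, and the claim follows. Since each $V_\eta$
is at least $\inf A$, the case $\eta=0$ gives (3). The claim also shows that
$\Theta_\eta$ is continuous and has a finite limit as $\min\tau_i\to\infty$.

An almost minimiser $v$ for $V_\eta(\xi)$ satisfies
$\Phi_\lambda(v)\leq V(\xi,\lambda)+2\eta$. So by \eqref{eq:b1},
\[
V_\eta(\xi)=V(\xi,\lambda)+\eta\,\Psi(\xi,b(\xi,\lambda))+O(\eta^{3/2})
\]
uniformly in $\xi$. Hence the sum of $\Psi(\xi,b(\xi,\lambda))$ over the sheets is
the uniform limit of $(\Theta_\eta-\Theta_0)/\eta$ as $\eta\to0$. It is therefore
continuous and has a limit as $\min\tau_i\to\infty$. Letting $h$ run over the
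monomials in $G'$, we get (1) by the Stone--Weierstrass theorem. In the same way,
the sum of the Dirac masses at the points $b(\xi,\lambda)$ converges weakly as
$\min\tau_i\to\infty$. These measures consist of a fixed number of unit masses, so
the limit has finite support and (2) follows.
\end{proof}

We say that a cell $Q$ is \emph{adapted} if it is homeomorphic to
$\sigma\times[0,\infty)$ for a simplex $\sigma$, and there is a projection with
the following properties. The function $\tau(\xi)=(\xi(z_i))_i$ satisfies
$\min\tau_i>R_0$ on $Q$, we have $\min\tau_i\to\infty$ at infinity in $Q$, and
every rational point $\xi\in Q$ is a sheet over $\tau(\xi)$.

\begin{lem}\label{lem:extend}
If $Q$ is an adapted cell, then $b$ extends to a continuous function on
$Q\times[1,\infty]$ with $b(\xi,\infty)=\beta(\xi)$. Moreover $b(\xi,1)$ has a
limit, and $V(\xi,1)$ remains bounded, as $\xi\to\infty$ in $Q$.
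\end{lem}

\begin{proof}
Fix $\lambda$ and a rational polytope $Q'\subset Q$ of the same dimension as $Q$.
The function $V(\cdot,\lambda)$ is convex and bounded on the rational points of
the relative interior of $Q'$. A bounded convex function on the interior of a
polytope extends continuously to the polytope \cite[Theorem 10.3]{Roc}, so it is
uniformly continuous. By \eqref{eq:b2}, $b(\cdot,\lambda)$ is uniformly continuous
on these rational points, and so extends to a continuous function $\bar b$ on
$Q'$.

Let $\xi$ be a rational boundary point of $Q'$, and write it as a limit of
interior rational points. Choose $G'$ so that the numbers $|h|$, $h\in G'$,
distinguish the distinct sheets over $\tau(\xi)$. By Lemma \ref{lem:sheets}(1),
the point $\bigl((|h|_\xi)_h,\bar b(\xi)\bigr)$ is an atom of the measure at
$\tau(\xi)$. Hence $\bar b(\xi)=b(\xi,\lambda)$. So $b(\cdot,\lambda)$ extends
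continuously to $Q$. Joint continuity, including at $\lambda=\infty$, follows from
\eqref{eq:b3} and \eqref{eq:b4}. The sets $\sigma\times[R,\infty)$ are connected,
so the remaining assertions follow from Lemma \ref{lem:sheets}(2) and (3).
\end{proof}

\section{Proof of the main theorem}

We first combine the lemmas into a criterion for contractibility.

\begin{prop}\label{prop:crit}
Let $Y,t,U,\omega$ be as in Section \ref{sec:lemmas}. Let $\bar X$ be a smooth
quasi-projective variety birational to $Y$, and let $\sum E_j$ be an snc divisor
on $\bar X$ whose dual complex $\D$ is connected and simplicial. Assume the
following.
\begin{enumerate}
\item[(a)] Every $v\in\Val$ has a centre on $\bar X$, and
$A_{\bar X}(v)\leq C_1A(v)+C_2$ for some constants $C_1>0$ and $C_2$.
\item[(b)] For each simplex $\sigma$ of $\D$ there is an adapted cell
$Q_\sigma\cong\sigma\times[0,\infty)$, compatibly with inclusions of faces. For
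$\xi=(q,R)\in Q_\sigma$, the vector $(\xi(E_j))_j$ is a positive multiple of the
barycentric coordinates of $q$.
\item[(c)] There is $c>0$ such that $\sum_jv(E_j)\geq c$ for every $v$ attached to
a rational point of some $Q_\sigma$.
\end{enumerate}
Then $\D$ is contractible.
\end{prop}

\begin{proof}
Note that (a) implies the standing assumption that $A$ is bounded below. Write
each $E_j$ as a difference of two globally generated divisors and clear
denominators. This gives finite sets $G_j,G_j'$ of nonzero elements of $\cO(Y)$
such that
\begin{equation}\label{eq:Ej}
v(E_j)=\min_{g\in G_j}v(g)-\min_{g\in G'_j}v(g)\qquad(v\in\Val).
\end{equation}
Let $G$ be their union. The extensions of $b$ given by Lemma \ref{lem:extend}
agree on common faces, since they agree at rational points. So we have a
continuous map $b$ on $\D\times[0,\infty)\times[1,\infty]$. As $\D$ is connected,
$b(q,R,1)$ converges uniformly to a constant as $R\to\infty$. First let $\lambda$
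go from $\infty$ to $1$ with $R=0$, and then let $R$ go from $0$ to $\infty$ with
$\lambda=1$. We obtain a homotopy in $[0,1]^G$ from $q\mapsto\beta(q,0)$ to a
constant map.

Along this homotopy the almost minimising valuations satisfy $A(v)\leq C$ for a
fixed $C$. In the first stage this holds because $A(\xi)$ is bounded, and in the
second because $V(\xi,1)$ is bounded. So the homotopy takes place in the closure
$\mathcal T$ of the set of points $\beta(v)$, where $v$ is attached to a rational
point of some $Q_\sigma$ and $A(v)\leq C$.

On a smooth variety in any characteristic, the log canonical threshold of an
effective divisor at a point is at least the reciprocal of its multiplicity there
\cite[\S3]{Zhu}. Thus $v(g)\leq C_gA_{\bar X}(v)$ for $g\in G$, and (a) shows that
$\mathcal T\subset(0,1]^G$. Formula \eqref{eq:Ej} therefore defines a continuous
function $(v(E_j))_j$ on $\mathcal T$. Its values lie in the cone over $\D$,
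because the $E_j$ with $v(E_j)>0$ all contain the centre of $v$, and they are
nonzero by (c). Normalising gives a continuous map $\rho:\mathcal T\to\D$, and
$\rho(\beta(q,0))=q$ by (b). Composing our homotopy with $\rho$ contracts $\D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n=\dim Z$ and let $E_j$ be the components of $E$, which is connected since
$Z$ is normal. We may assume that $Z$ is affine and that there is an $r$-canonical
form $\omega_0$ with divisor $-r\Delta$.

We begin with the projections. Let $\sigma$ be a simplex of $\D(E)$. Choose a
general closed point of the corresponding stratum, and local coordinates
$\zeta_1,\dots,\zeta_n$ there which include equations of the $E_j$, $j\in\sigma$.
Choose a nonzero $h\in\cO(Z)$, vanishing at $0$, with all $h\zeta_i\in\cO(Z)$. Let
$(p_1,\dots,p_n):Z\to\A^n$ be a finite morphism taking $0$ to the origin, and put
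\[
z_i=h\zeta_i+p_i^M .
\]
The functions $h\zeta_i$ are integral over $k[p_1,\dots,p_n]$. So for large $M$,
any valuation which is negative on some $p_i$ is negative on some $z_i$. Hence
$z=z^\sigma:Z\to\A^n$ is finite.

Let $\xi$ be the monomial valuation with rational weights $a_j\geq0$ on the $E_j$,
$j\in\sigma$, not all zero. Then $\xi(z_i)\geq\sum a_j$. For large $M$,
independent of $\xi$, we have $\xi(p_i^M)>\xi(h\zeta_i)$. Order the monomials of
$k[[\zeta]]$ first by $\xi$ and then lexicographically. If $h$ has initial
exponent $\mathbf a\in\mathbb N^n$, then $z_i$ has initial exponent
$\mathbf a+\mathbf e_i$. These $n$ vectors have determinant $1+|\mathbf a|\neq0$.
So distinct monomials in $z$ have distinct initial exponents, and $\xi$ restricts
to a monomial valuation of $k(z)$.

Let $W$ be the union of the finite sets $(z^\sigma)^{-1}(0)$ and let $I$ be its
ideal. Take $Y$ to be the normalisation of $\Spec\cO(Z)[t,I/t]$, and put
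\[
U=Z_{\rm reg}\times\mathbb G_m\subset Y^\circ=Z\times\mathbb G_m,\qquad
\omega=\omega_0\otimes(dt)^{\otimes r},\qquad\bar X=X\times\A^1 .
\]
Then $\Val$ consists of the divisorial valuations with $v(t)=1$, $v\geq0$ on
$\cO(Z)$ and $v(I)\geq1$. A power of $I$ lies in the ideal generated by
$z^\sigma$, so each $z^\sigma$ is a projection for a suitable $R_0$.

We verify the hypotheses of Proposition \ref{prop:crit} for the divisors
$E_j\times\A^1$. Since $f$ is proper, each $v\in\Val$ has a centre on $\bar X$.
Write $K_X+\Delta_X=f^*(K_Z+\Delta)$. As the pair is klt, $\Delta_X\leq c_0E^+$
for some $0\leq c_0<1$. As $E^+$ is snc, $v(E^+)\leq A_{\bar X}(v)$. Therefore
\[
A(v)=A_{\bar X}(v)-v(\Delta_X)\geq(1-c_0)A_{\bar X}(v),
\]
which is (a). Let $Q_\sigma$ consist of the monomial valuations with weight $1$ on
$\{t=0\}$ and weights $a_j\geq0$ on $E_j\times\A^1$, $j\in\sigma$, where
$\sum a_j\geq R$ for a fixed large integer $R$. By what was shown above these are
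adapted cells, and (b) holds. Finally, let $v$ be attached to a rational point of
$Q_\sigma$. Its centre on $Z$ is a point of $W$, and by \eqref{eq:order} this
point is $0$. So $v(\mathfrak m_0)\geq1$. Since
$\cO_X(-iE)\subset\mathfrak m_0\cO_X$ for some $i$, we get $\sum v(E_j)\geq1/i$,
which is (c).
\end{proof}

\begin{rem}
A klt pair over $\mathbb C$ with a projective log resolution can be reduced modulo
a large prime without changing the dual complex or the discrepancies. So Theorem
\ref{thm:main} also gives a proof of the klt case of \cite[Theorem 2]{dFKX} which
does not use the minimal model program.
\end{rem}

\section{An application}

We now apply Proposition \ref{prop:crit} to the cone over a family of log Fano
varieties. The cone is klt only away from the special fibre. This does no harm,
because the normalisation $v(t)=1$ bounds the contribution of that fibre.

\begin{proof}[Proof of Theorem \ref{thm:fano}]
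We may assume that $n=\dim X\geq2$. Choose a rational function $t$ on the smooth
completion of $T$ whose only zero is $0$. Shrink $T$ so that it is affine and
finite over an open subset of $\A^1$ via $t$; we shall shrink it further in the
same way when needed. On $X$ write $\dv t=\sum N_jE_j$. The divisor $E$ is
connected, since $\phi_*\cO_X=\cO_T$.

Choose $r$ so that $L=\cO_Z(-r(K_Z+\Delta))$ is a relatively very ample line
bundle, and let
\[
Y^\circ=\Spec\bigoplus_{m\geq0}H^0(Z,L^m).
\]
This is a normal variety of dimension $n+1$. Let $U$ be the total space of
$L^{-1}$ over $Z_{\rm reg}$ with the zero section removed. Its complement in
$Y^\circ$ has codimension at least two. If $\omega_0$ is a local generator of
$L^{-1}$ and $s$ is the corresponding fibre coordinate, then
$\omega=s\,(ds/s)^{\otimes r}\otimes\omega_0$ is independent of $\omega_0$ and has
no zeros on $U$. Choose homogeneous generators $y_i$ of positive degree for
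$\cO(Y^\circ)$ over $\cO(T)[1/t]$, and let $Y$ be the normalisation of
$\Spec\cO(T)[(y_i)_i]$. Extend the pullback of $L$ to a line bundle on $X$, and
let $\bar X$ be the $\mathbb P^1$-bundle over $X$ compactifying the total space of
its inverse. Denote its zero and infinity sections by $X_0$ and $X_\infty$. We use
the same letters for divisors on $X$ and their pullbacks to $\bar X$.

Every $v\in\Val$ has a centre on $\bar X$, which is proper over $T$. It satisfies
$\sum N_jv(E_j)=1$, and this gives condition (c). The $y_i$, viewed as sections on
$X$, have zeros in common and poles only along $E$. Hence
\[
\min_i\,v(y_i)/\deg y_i=v(X_0)-v(X_\infty)+O(1).
\]
The left side is nonnegative and $X_0\cap X_\infty=\emptyset$, so $v(X_\infty)$ is
bounded on $\Val$. Up to a divisor supported on $E$, we have
\[
-\tfrac1r\dv\omega=\Delta_X+(1-\tfrac1r)X_0+(1+\tfrac1r)X_\infty ,
\]
where $\Delta_X$ is the closure of the crepant pullback of $\Delta$. The divisor
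$\Delta_X+(1-\frac1r)X_0$ has snc support and coefficients less than $1$. As in
the proof of Theorem \ref{thm:main}, it follows that
$A(v)\geq(1-c_0)A_{\bar X}(v)-C$ with $c_0<1$. This is (a).

For a simplex $\sigma$, let $Q_\sigma$ consist of the monomial valuations with
weights $a_j\geq0$ on the $E_j$, $j\in\sigma$, and weight $a\geq R$ on $X_0$,
where $\sum N_ja_j=1$. It remains to show that these are adapted cells for large
$R$. Take coordinates $\zeta_1,\dots,\zeta_n$ on $X$ at a general closed point of
the stratum. Choose them to include equations of the $E_j$, $j\in\sigma$, with
$\zeta_1$ one of these equations. For large $m$ there is a nonzero
$h\in H^0(Z,L^m)$ such that $h\zeta_2,\dots,h\zeta_n\in H^0(Z,L^m)$. There are
also $z'_1,\dots,z'_n\in H^0(Z,L^m)$ with no common zero on the generic fibre,
which has dimension $n-1$. Put
\[
z_1=h+c\,t^Mz_1',\qquad z_i=h\zeta_i+c\,t^Mz'_i\quad(i\geq2).
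\]
Take $M$ so large that, in each sum, the second term has a greater value than the
first at every point of $Q_\sigma$. This is possible because both terms are
homogeneous of degree $m$ and $\sigma$ is compact. For general $c\in k$ the $z_i$
have no common zero on the generic fibre. After shrinking $T$, the morphism
$(t,z)$ is then finite on $Y^\circ$. Each $y_i$ satisfies a homogeneous integral
equation over $\cO(T)[1/t][z]$, so $v(y_i)\geq0$ as soon as $v(t)=1$ and all
$v(z_i)$ are large. Thus $z$ is a projection.

On $Q_\sigma$ we have $\xi(z_i)=ma+O(1)$. For rational $\xi\in Q_\sigma$, order
the monomials in $(\zeta,s)$ by $\xi$ and then lexicographically. The initial
exponents of $t$, $z_1$ and $z_i$, $i\geq2$, have the form
\[
(\mathbf N,0),\qquad(\mathbf a,m),\qquad(\mathbf a+\mathbf e_i,m),
\]
where the first coordinate of $\mathbf N$ is positive. They are linearly
independent, so $\xi$ restricts to a monomial valuation of $k(t,z)$. Hence
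$Q_\sigma$ is adapted for large $R$, and (b) holds. The theorem follows from
Proposition \ref{prop:crit}.
\end{proof}

\begin{rem}
In characteristic zero, \cite[Theorem 4]{dFKX} covers all rationally connected
fibres. Our argument uses the positivity of $-(K_Z+\Delta)$ to make the cone klt,
and we do not prove the corresponding statement for arbitrary separably rationally
connected fibres in characteristic $p$. Nor do we treat mixed characteristic,
where the Frobenius argument in Lemma \ref{lem:key} is not available.
\end{rem}

\end{document}
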